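\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, bm, enumitem, mathptmx}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}[1]{{{\mathbb G}_{m}^{#1}}}
\newcommand{\M}{{\mathbf M}}
\newcommand{\B}{{\mathscr B}}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\isomto}{{\stackrel{\sim}{\;\longrightarrow\;}}}
\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
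\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{entry}[thm]{}
\numberwithin{equation}{subsection}

\begin{document}

\title{{\bf Frobenius periodicity of projective modules\\ and set-theoretic complete intersections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P$ be a projective module of rank $r$ over a commutative ring of prime characteristic. We show that $[P]-r$ is torsion in $K_0$ if and only if two distinct Frobenius iterates pull $P$ back to isomorphic modules, if and only if $P$ is induced from a torsor under a finite group scheme. There is no hypothesis on the rank or on the ring. The proof combines affine representability over ${\mathbb F}_p$ with the rational ${\mathbb A}^1$-homotopy theory of split quadrics. We deduce that in positive characteristic a local complete intersection in affine space, of any dimension and codimension, is a set-theoretic complete intersection as soon as its conormal module has torsion class. In particular, a smooth affine variety with torsion Chern classes is a set-theoretic complete intersection in every embedding in affine space.
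\end{abstract}

\section{Introduction}
Fix a prime $p$ and a commutative $\F_p$-algebra $R$ with Frobenius endomorphism $F$. Let $P$ be a finitely generated projective $R$-module of constant rank $r \geq 1$, and write $F^{a*}P$ for its extension of scalars along $F^a$. We say that $P$ has {\em torsion class} if $[P]-r$ is a torsion element of $K_0(R)$. Stably free modules have torsion class. On a smooth affine variety, the condition says that the Chern classes $c_i(P)$, $i>0$, are torsion in the Chow ring.

Frobenius acts on $K_0(R)$ as the Adams operation $\psi^p$. If $P$ has torsion class, it follows that the {\em stable} classes of the modules $F^{a*}P$ eventually repeat. When $r$ exceeds the dimension of a Noetherian ring $R$, Bass's cancellation theorem turns this into a statement about the modules themselves. In smaller rank, isomorphism classes are governed, even for smooth $R$, by the unstable $\aone$-homotopy sheaves of $\op{BGL}_r$, few of which are known. Our first result is that the modules repeat in every rank and over every ring.

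\begin{thmintro}[See Theorem~\ref{thm:main}]
\label{thmintro:main}
Assume $R$ is a commutative $\F_p$-algebra and $P$ is a finitely generated projective $R$-module of constant rank $r \geq 1$. The following conditions are equivalent.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The module $P$ has torsion class.
\item There are integers $0 \leq a<b$ such that $F^{a*}P \cong F^{b*}P$.
\item The structure group of $P$ reduces to a finite subgroup scheme of $\op{GL}_{r,\F_p}$.
\item The module $P$ becomes free over a finite locally free, faithfully flat $R$-algebra.
\item There are $r$ homogeneous elements of positive degree in $\Sym_R(P)$ that generate an ideal containing $\Sym^m_R(P)$ for all large $m$.
\end{enumerate}
\end{thmintro}

Thus every stably free module in characteristic $p$ is induced from a torsor under a finite group scheme. Over a perfect ring it even comes from an \'etale local system (Corollary~\ref{cor:perfect}). This has no counterpart in characteristic $0$. The complex quadric $\op{Q}_5$ given by $\sum_{i=1}^3 x_iy_i=1$ is simply connected, yet the kernel of the row $(x_1,x_2,x_3)$ is stably free and not free \cite{Raynaud}.

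\begin{remintro}
The implication (2) $\Rightarrow$ (3) is a well-known consequence of Lang's theorem; see Lange--Stuhler \cite{LS}. On a smooth projective variety over an algebraically closed field, the bundles with finite structure group are Nori's essentially finite bundles \cite{Nori}, and the analog of (4) $\Rightarrow$ (3) is a theorem of Biswas--dos Santos \cite{BdS}. There, torsion Chern classes do not suffice, since semistability is also required. The new implication in Theorem~\ref{thmintro:main} is (1) $\Rightarrow$ (2).
\end{remintro}

Our motivation comes from the theory of complete intersections, one of the reasons for studying the quadrics $\op{Q}_{2n}$ in all characteristics \cite{Asok}. A question of Murthy asks whether every local complete intersection of codimension $c$ in affine space is the zero set of $c$ polynomials (see \cite{Murthy75,Lyubeznik}). Boraty\'nski proved this when the conormal module is free \cite{Bor78}. In positive characteristic we can replace freeness by a condition in rational $K$-theory.

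\begin{thmintro}[See Theorem~\ref{thm:stci} and Corollary~\ref{cor:smooth}]
\label{thmintro:stci}
Assume $k$ is a field of characteristic $p>0$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item Let $Z \subset \A^n_k$ be a local complete intersection of pure codimension $c \geq 1$. If its conormal module has torsion class, then $Z$ is the zero set of $c$ polynomials.
\item If $Z$ is a smooth affine $k$-variety whose Chern classes $c_i(T_Z)$, $i>0$, are torsion, then $Z$ is a set-theoretic complete intersection in every closed embedding in an affine space.
\end{enumerate}
\end{thmintro}

For example, a smooth affine variety that is a complete intersection in one embedding is a set-theoretic complete intersection in all of them.

\begin{remintro}
Other classical cases of Murthy's question restrict the dimension of $Z$. For curves it was settled by Ferrand, Szpiro and Mohan Kumar (see \cite{Szpiro,MohanKumar}), and Cowsik--Nori treated arbitrary curves in characteristic $p$ \cite{CN}. Surfaces over $\overline{\F}_p$ are treated in \cite{BMS,Das}. A stably free conormal module is free when $c>\dim Z$, so Boraty\'nski's theorem covers that case. Theorem~\ref{thmintro:stci} imposes no relation between $c$ and $\dim Z$.

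We do not settle Murthy's question in general, and we prove nothing about it in characteristic $0$. Our equations come from homogeneous equations for the zero section of the normal bundle. By the implication (5) $\Rightarrow$ (1) above, such equations exist only in the torsion case, so the remaining cases need a different construction.
\end{remintro}

To prove Theorem~\ref{thmintro:main}, we pull $P$ back from a smooth affine variety $Y$ over $\F_p$ that is stratified by products of affine spaces and tori and has torsion Chow groups in positive codimension. Affine representability \cite{Morel,AHW} reduces the study of vector bundles on $Y$ to obstruction theory. We do not know that the obstruction groups are finite, and we avoid computing them. They are torsion, by the description of the rationalized quadrics $\op{Q}_{2n-1}$ due to Asok--Fasel--Hopkins \cite{AFH}. Moreover, Frobenius acts on them by operators that are integral over $\Z$, because of the stratification. These two facts force every Frobenius orbit to be finite. Lang's theorem then produces the finite structure group, and Dickson's invariants \cite{Dickson} produce the equations.

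The argument was suggested by Quillen's description of the $K$-theory of a finite field through the homotopy fixed points of an Adams operation \cite{Quillen72}, and by the pigeonhole argument of \cite{LS}. The reduction of Murthy's question to the normal bundle is due to Boraty\'nski \cite{Bor78,Bor86}.

\section{Frobenius orbits of vector bundles}
In this section, sheaves and their cohomology are taken in the Nisnevich topology on smooth $\F_p$-schemes. We write $F$ for the absolute Frobenius of any $\F_p$-scheme. It is a morphism over $\F_p$ and commutes with all other morphisms. Section~\ref{ss:classifying} collects the facts we need about $\op{BGL}_r$. Section~\ref{ss:orbits} proves the finiteness of Frobenius orbits on suitably stratified varieties, and Section~\ref{ss:proof} deduces Theorem~\ref{thmintro:main}.

\subsection{The classifying space of the general linear group}
\label{ss:classifying}
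We use Morel's theory of strictly $\aone$-invariant sheaves \cite{Morel}. Over a finite field it relies on the presentation lemma proved in \cite{HK}.

\subsubsection*{Contractions}
Suppose $\M$ is a strictly $\aone$-invariant sheaf of abelian groups. For $t \geq 0$, the contraction $\M_{-t}$ sends $U$ to the group of pointed maps $\gm{\wedge t} \wedge U_+ \to \M$. By \cite[Theorem 6.13]{Morel}, applied to Eilenberg--Mac Lane spaces, we have
\begin{equation}
\label{eq:spheres}
\widetilde{H}^i(S^c \wedge \gm{\wedge t},\M)=
\begin{cases}
\M_{-t}(\F_p) & \text{if } i=c,\\
0 & \text{otherwise.}
\end{cases}
\end{equation}

\begin{entry}[Power maps]
\label{entry:power}
For $t \geq 1$, the symbol map identifies $\M_{-t}$ with the sheaf of homomorphisms $\mathbf{K}^{MW}_t \to \M$ (see \cite[Theorem 3.37]{Morel} and \cite[Lemma 5.1.3]{AWW}). In particular, $\M_{-t}$ is a module over $GW(\F_p)$. For $n \geq 1$ one has $[u^n]=n_\epsilon[u]$, where $n_\epsilon=\sum_{j=1}^n\langle(-1)^{j-1}\rangle$ \cite[Lemma 3.14]{Morel}. Hence the $n$-th power map on one factor $\gm{}$ acts on $\M_{-t}$ as multiplication by $n_\epsilon$. The element $n_\epsilon$ is integral over $\Z$, because $\langle -1\rangle^2=1$. It is invertible in $GW(\F_p)\otimes\Q=\Q$, because it has rank $n$.
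\end{entry}

If $\gm{}$ acts on $\M$ and $L$ is a line bundle on a smooth scheme $Y$, we write $\M(L)$ for the sheaf on $Y$ obtained by twisting $\M$ by the $\gm{}$-torsor of $L$.

\subsubsection*{The Postnikov tower}
Fix $r \geq 1$, and let $\B$ be the motivic localization of $\op{BGL}_r$. For a smooth affine $\F_p$-scheme $Y$, affine representability \cite[Theorem 1]{AHW} gives a bijection, natural in $Y$, between $[Y,\B]$ and the set of isomorphism classes of rank $r$ vector bundles on $Y$.

The space $\B$ is connected, and the determinant identifies $\bpi_1(\B)$ with $\gm{}$. For $i \geq 2$ the sheaf $\bpi_i:=\bpi_i(\B)\cong\bpi_{i-1}^{\aone}(\op{SL}_r)$ is strictly $\aone$-invariant and carries an action of $\bpi_1(\B)=\gm{}$. Write $\B_i$ for the $i$-th Postnikov truncation, so that $\B_1=\op{B}\gm{}$.

\begin{entry}[Obstruction theory]
\label{entry:obstruction}
Let $Y$ be a smooth $\F_p$-scheme. We use the following standard facts; see \cite[Appendix B]{Morel} and \cite[\S 6]{AF}.
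\begin{enumerate}[noitemsep,topsep=1pt]
\item Suppose $i \geq 2$, and let $\xi:Y\to\B_{i-1}$ be a map with associated line bundle $L$. The set $\Lambda(\xi)$ of homotopy classes of lifts of $\xi$ to $\B_i$ is either empty or a torsor under $H^i(Y,\bpi_i(L))$. This structure is natural for pullback in $Y$ and for homotopies of $\xi$.
\item The map $[Y,\B]\to[Y,\B_i]$ is bijective for $i>\dim Y$.
\end{enumerate}
\end{entry}

\begin{lem}
\label{lem:action}
For $i \geq 2$, the $r$-th powers in $\gm{}$ act trivially on $\bpi_i$, and all of $\gm{}$ acts trivially on $\bpi_i\otimes\Q$.
\end{lem}

\begin{proof}
Tensor product gives a map $\op{B}\gm{}\times\B\to\B$ that restricts to the identity on the second factor. It is an isomorphism on $\bpi_i$ for $i \geq 2$, and it sends $u\in\bpi_1(\op{B}\gm{})$ to $u^r\in\bpi_1(\B)$. The fundamental group of the first factor acts trivially on the higher homotopy sheaves of the product. This gives the first assertion.

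For the second, set $\M=\bpi_i\otimes\Q$ and write $\rho$ for the action. Let $x\in\M(U)$, and let $z$ be the coordinate on $\gm{}$. The section $\mu=\rho(z)x-x$ of $\M$ over $\gm{}\times U$ vanishes along $z=1$, so it lies in $\M_{-1}(U)$. Its pullback along $z\mapsto z^r$ is zero by the first assertion. By \ref{entry:power} this says that $r_\epsilon\mu=0$, and therefore $\mu=0$. Evaluating $z$ at a unit $u$ on $U$ gives $\rho(u)x=x$.
\end{proof}

\subsubsection*{Rational homotopy sheaves}
Write ${\mathcal H}^a(\Q(j))$ for the rational motivic cohomology sheaves. The main external input to our proof is the following.

\begin{thm}[Asok, Fasel, Hopkins]
\label{thm:rational}
For $i \geq 2$, there is an isomorphism of sheaves
\[
\bpi_i\otimes\Q\;\cong\;\bigoplus_{j=2}^r{\mathcal H}^{2j-i}(\Q(j)).
\]
\end{thm}

\begin{proof}
There is nothing to prove for $r=1$, so assume $r \geq 2$. Over a field that is not formally real, $\op{SL}_r$ is $\aone$-weakly equivalent to $\prod_{j=2}^r(\A^j\setminus 0)$ after inverting $(r-1)!$ \cite[Theorem 3]{AFH}. Over such a field, the fundamental class $\A^j\setminus 0\simeq\op{Q}_{2j-1}\to K(\Z(j),2j-1)$ is a rational $\aone$-weak equivalence \cite[Theorem 5]{AFH}. All these spaces are products of $\aone$-simply connected spaces and $\aone$-connected $H$-spaces. Rationalization therefore tensors their homotopy sheaves with $\Q$ \cite[\S 4]{AFH}. It remains to take $\bpi_{i-1}^{\aone}$.
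\end{proof}

\subsection{Finiteness of Frobenius orbits}
\label{ss:orbits}
We now restrict to varieties on which the effect of Frobenius can be read off in coordinates.

\begin{defn}
\label{defn:strat}
A {\em coordinate stratification} of a smooth $\F_p$-variety $Y$ is a sequence of open subschemes $\emptyset=U_0\subset\cdots\subset U_s=Y$ with the following property. Each $S_j=U_j\setminus U_{j-1}$ is contained in an open subscheme $V_j\subset Y$ for which there is an isomorphism of pairs
\[
(V_j,S_j)\;\cong\;\big(\A^c\times\A^a\times\gm{b},\;\{0\}\times\A^a\times\gm{b}\big),
\]
where $a$, $b$ and $c$ may depend on $j$.
\end{defn}

Since $S_j$ is closed in both $U_j$ and $V_j$, excision gives, for any sheaf $\mathcal F$ of abelian groups on $Y$, exact sequences
\begin{equation}
\label{eq:localization}
H^i_{S_j}(V_j,{\mathcal F})\longrightarrow H^i(U_j,{\mathcal F})\longrightarrow H^i(U_{j-1},{\mathcal F}).
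\end{equation}

\subsubsection*{Integrality of Frobenius}
We call an endomorphism of an abelian group {\em integral} if it is annihilated by a monic polynomial with integer coefficients. This property passes to invariant subgroups, quotients and extensions.

\begin{lem}
\label{lem:stratum}
Let $(V,S)$ be a pair as in Definition~\ref{defn:strat}, and let $\M$ be strictly $\aone$-invariant. Then $H^i_S(V,\M)=0$ for $i\neq c$, and
\[
H^c_S(V,\M)\;\cong\;\bigoplus_{J\subset\{1,\ldots,b\}}\M_{-c-|J|}(\F_p).
\]
The endomorphism $F^*$ of this group is integral.
\end{lem}

\begin{proof}
Frobenius raises every coordinate to the $p$-th power. There are $\aone$-weak equivalences
\[
V/(V\setminus S)\;\simeq\;(\aone/\gm{})^{\wedge c}\wedge(\gm{b})_+\;\simeq\;S^c\wedge\gm{\wedge c}\wedge(\gm{b})_+ .
\]
They are induced by identifications of quotients and by the projections of affine spaces to the point, so they commute with Frobenius. The projections and unit sections of the factors of $\gm{b}$ also commute with Frobenius. They split the reduced cohomology of the right-hand side as the sum, over the subsets $J$, of the reduced cohomology of $S^c\wedge\gm{\wedge(c+|J|)}$. The formula now follows from \eqref{eq:spheres}. By \ref{entry:power}, $F^*$ acts on the summand indexed by $J$ as $(p_\epsilon)^{c+|J|}$, which is integral.
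\end{proof}

\begin{prop}
\label{prop:integral}
Assume $Y$ has a coordinate stratification. Let $\M$ be a strictly $\aone$-invariant sheaf with an action of $\gm{}$ that is trivial on $r$-th powers. Suppose $L$ is a line bundle on $Y$ and $\theta:F^{e*}L\isomto L$ is an isomorphism, with $e \geq 1$. For every $i$, the composite
\[
\Phi:\;H^i(Y,\M(L))\xrightarrow{\;F^{e*}\;}H^i(Y,\M(F^{e*}L))\xrightarrow{\;\theta\;}H^i(Y,\M(L))
\]
is integral.
\end{prop}

\begin{proof}
Frobenius preserves all open and closed subsets of $Y$, so $\Phi$ acts compatibly on the terms of \eqref{eq:localization}. By induction on $j$, it is enough to show that $\Phi$ is integral on $H^i_S(V,\M(L))$ for each pair $(V,S)=(V_j,S_j)$.

As $\op{Pic}(V)=0$, we may trivialize $L$ on $V$. Then $\theta$ becomes a unit $u$ on $V$, and $\Phi$ becomes the operator $\rho(u)\circ F^{e*}$ on $H=H^i_S(V,\M)$, where $\rho$ denotes the action of units. The group ${\mathcal O}(V)^\times\cong\F_p^\times\times\Z^b$ acts through its quotient by $r$-th powers, which is finite. Hence the subring $C\subset\op{End}(H)$ generated by the operators $\rho(v)$ is a finitely generated abelian group. So is the subring $\Z[F^*]$, by Lemma~\ref{lem:stratum}.

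The relation $F^*\rho(v)=\rho(v^p)F^*$ shows that the additive span $C\cdot\Z[F^*]$ is a subring of $\op{End}(H)$. It is a finitely generated abelian group and it contains $\Phi$. Therefore $\Phi$ is integral.
\end{proof}

\subsubsection*{Torsion in the obstruction groups}

\begin{prop}
\label{prop:torsion}
Assume $Y$ has a coordinate stratification, $i \geq 2$, and $CH^i(Y)\otimes\Q=0$. For every line bundle $L$ on $Y$, the group $H^i(Y,\bpi_i(L))$ is torsion.
\end{prop}

\begin{proof}
Nisnevich cohomology commutes with filtered colimits, and the twist by $L$ disappears rationally by Lemma~\ref{lem:action}. By Theorem~\ref{thm:rational}, it suffices to show that $H^i(Y,\M)=0$ for $\M={\mathcal H}^{2j-i}(\Q(j))$ and $2\leq j\leq r$.

If $j=i$, then $\M=\mathbf{K}^M_i\otimes\Q$, and Bloch's formula gives $H^i(Y,\M)=CH^i(Y)\otimes\Q=0$.

Suppose $j\neq i$. By the cancellation theorem \cite{Voevodsky}, the group $\M_{-t}(\F_p)$ equals $H^{2j-i-t}(\F_p,\Q(j-t))$ for $t\leq j$, and it vanishes for $t>j$. The higher $K$-groups of $\F_p$ are finite \cite{Quillen72}, so the rational motivic cohomology of $\F_p$ is concentrated in bidegree $(0,0)$. That bidegree would require $t=j=i$. Thus $\M_{-t}(\F_p)=0$ for all $t \geq 0$. Lemma~\ref{lem:stratum} and \eqref{eq:localization} now show that all the cohomology of $Y$ with coefficients in $\M$ vanishes.
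\end{proof}

\begin{thm}
\label{thm:orbits}
Assume $Y$ is a smooth affine $\F_p$-variety with a coordinate stratification, and that $CH^i(Y)\otimes\Q=0$ for all $i>0$. For every vector bundle $E$ on $Y$, the bundles $F^{a*}E$, $a \geq 0$, lie in finitely many isomorphism classes.
\end{thm}

\begin{proof}
We may assume that $E$ has rank $r \geq 1$. Let $x\in[Y,\B]$ be its class, and let $x_i$ be the image of $x$ in $[Y,\B_i]$. By affine representability and \ref{entry:obstruction}(2), it suffices to prove that each $x_i$ has finite orbit under $F^*$. We argue by induction on $i$.

For $i=1$, the group $[Y,\B_1]=\op{Pic}(Y)$ is torsion and $F^*$ is multiplication by $p$, so all orbits are finite.

Suppose $i \geq 2$ and that $x_{i-1}$ has finite orbit. After replacing $x$ by $F^{a*}x$ for a suitable $a$, we may assume that $F^{e*}x_{i-1}=x_{i-1}$ for some $e \geq 1$. Choose a map $\xi:Y\to\B_{i-1}$ representing $x_{i-1}$ and a homotopy $h$ from $\xi\circ F^e$ to $\xi$. Let $L$ be the line bundle associated with $\xi$. The homotopy $h$ induces an isomorphism $\theta:F^{e*}L\isomto L$. Set $H=H^i(Y,\bpi_i(L))$, and let $\Phi$ be the endomorphism of $H$ defined by $\theta$ as in Proposition~\ref{prop:integral}.

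The set $\Lambda(\xi)$ contains an element $\lambda$ mapping to $x_i$, so it is a torsor under $H$. Precomposition with $F^e$, followed by transport along $h$, defines a map
\[
\sigma:\Lambda(\xi)\longrightarrow\Lambda(\xi\circ F^e)\isomto\Lambda(\xi).
\]
The forgetful map $\Lambda(\xi)\to[Y,\B_i]$ intertwines $\sigma$ with $F^{e*}$. By the naturality in \ref{entry:obstruction}(1), we have $\sigma(\lambda+\alpha)=\sigma(\lambda)+\Phi(\alpha)$ for $\alpha\in H$. Writing $\sigma(\lambda)=\lambda+\gamma$, we obtain
\[
\sigma^m(\lambda)=\lambda+(1+\Phi+\cdots+\Phi^{m-1})\gamma\;\in\;\lambda+\Z[\Phi]\gamma
\]
for all $m \geq 1$. The group $\Z[\Phi]\gamma$ is finitely generated by Lemma~\ref{lem:action} and Proposition~\ref{prop:integral}, and it is torsion by Proposition~\ref{prop:torsion}. It is therefore finite. Hence $x_i$ has finite orbit under $F^{e*}$, and so under $F^*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmintro:main}}
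\label{ss:proof}

\subsubsection*{The universal example}
Fix integers $N \geq r \geq 1$, $n \geq 1$ and $l \geq 0$, and set $m=nr+l$. Let $X$ be the $\F_p$-scheme of idempotent $N\times N$ matrices of rank $r$, and let $E$ be the image of the universal idempotent. Define
\[
Y=Y(r,N,n,l):=\op{Isom}_X\big(E^{\oplus n}\oplus{\mathcal O}^{\oplus l},\,{\mathcal O}^{\oplus m}\big).
\]
The scheme $X$ is affine. Sending an idempotent to its image makes it a torsor under a vector bundle over the Grassmannian $\op{Gr}_r(\A^N)$. Since $Y$ is a $\op{GL}_m$-torsor over $X$, it is a smooth affine variety. We also write $E$ for the pullback of $E$ to $Y$.

\begin{lem}
\label{lem:universal}
The variety $Y$ has a coordinate stratification, and $CH^i(Y)\otimes\Q=0$ for $i>0$.
\end{lem}

\begin{proof}
For a subset $\tau\subset\{1,\ldots,N\}$ with $r$ elements, let $W_\tau\cong\A^{r(N-r)}$ be the standard chart of the Grassmannian on which the Pl\"ucker coordinate indexed by $\tau$ is invertible. By the echelon form, the Schubert cell $C_\tau$ is a coordinate subspace of $W_\tau$. Over $W_\tau$ the tautological bundle and the torsor $X$ are both trivial. We may thus fix an isomorphism
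\[
Y|_{W_\tau}\;\cong\;W_\tau\times\A^{r(N-r)}\times\op{GL}_m
\]
over $W_\tau$.

Let $B=TU\subset\op{GL}_m$ be the upper triangular subgroup, and let $U^-$ be the lower unitriangular subgroup. For a permutation matrix $w$, the open set $wU^-B$ is isomorphic to $U^-\times T\times U$. It contains the Bruhat cell $BwB=w(U^-\cap w^{-1}Uw)B$, which is cut out in it by the vanishing of certain matrix entries of $U^-$. Consequently the pair
\[
S_{\tau,w}=C_\tau\times\A^{r(N-r)}\times BwB\;\subset\;V_{\tau,w}=W_\tau\times\A^{r(N-r)}\times wU^-B
\]
has the form required in Definition~\ref{defn:strat}.

The sets $S_{\tau,w}$ partition $Y$. List the $\tau$ so that $\dim C_\tau$ is non-increasing, list the $w$ so that $\dim BwB$ is non-increasing, and order the pairs $(\tau,w)$ lexicographically. The boundary of a Schubert or Bruhat cell is a union of cells of smaller dimension. Hence the closure of each $S_{\tau,w}$ meets no earlier stratum. The unions of the initial segments are therefore open, and they form a coordinate stratification.

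Finally, $Y$ is open in a vector bundle over $X$. By localization and homotopy invariance, the pullback $CH^*(\op{Gr}_r(\A^N))\to CH^*(Y)$ is surjective. Thus $CH^*(Y)$ is generated by the Chern classes of $E$. On $Y$, the total Chern class satisfies $c(E)^n=1$. Taking logarithms gives $c(E)=1$ in $CH^*(Y)\otimes\Q$.
\end{proof}

\subsubsection*{Finite structure groups and their invariants}
The next two lemmas are classical in substance, going back to \cite{Lang,LS} and \cite{Dickson}. We include proofs over an arbitrary base. In both, $P$ is a projective module of rank $r \geq 1$ over a commutative $\F_p$-algebra $R$.

\begin{lem}
\label{lem:lang}
Suppose $F^{a*}P\cong F^{b*}P$ with $0\leq a<b$, and set $q=p^{b-a}$. Then the structure group of $P$ reduces to the finite group scheme
\[
\Gamma_{a,b}=\{g\in\op{GL}_r \mid F^a(g)=F^b(g)\}.
\]
If $a=0$, this is the constant group $\op{GL}_r(\F_q)$.
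\end{lem}

\begin{proof}
Let $G=\op{GL}_r$ act on itself by $g\cdot x=F^b(g)\,x\,F^a(g)^{-1}$. The scheme of isomorphisms $F^{a*}P\to F^{b*}P$ is the bundle with fiber $G$ associated with the frame bundle of $P$ through this action. The orbit map of the identity is $F^a$ followed by the Lang map $g\mapsto F^{b-a}(g)g^{-1}$. The first map is finite and faithfully flat. The second is a finite \'etale covering, by Lang's theorem \cite{Lang}. Hence $\Gamma_{a,b}$ is finite, and the orbit map identifies $G$ with the fppf quotient $G/\Gamma_{a,b}$. A section of the associated bundle is then a reduction of structure group to $\Gamma_{a,b}$.
\end{proof}

\begin{lem}
\label{lem:dickson}
If $F^{a*}P\cong F^{b*}P$ with $0\leq a<b$, then $P$ satisfies condition \textup{(5)} of Theorem~\ref{thmintro:main}.
\end{lem}

\begin{proof}
Set $P'=F^{a*}P$ and $q=p^{b-a}$. By Lemma~\ref{lem:lang}, the module $P'$ is associated with a $\op{GL}_r(\F_q)$-Galois extension $R\to R'$. Enlarging the Galois extension if necessary, we may assume that $R'$ is an $\F_q$-algebra. Then $P'\otimes_RR'$ has a basis $x_1,\ldots,x_r$ whose $\F_q$-span $W$ is preserved by the Galois group. The polynomial with root set $W$ is $\F_q$-linear, so in $\Sym_{R'}(P'\otimes_RR')[T]$ we have
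\[
\prod_{w\in W}(T-w)=T^{q^r}+\sum_{i=0}^{r-1}D_i\,T^{q^i},\qquad \deg D_i=q^r-q^i.
\]
The coefficients $D_i$ are Galois invariant, so they lie in $\Sym_R(P')$. Substituting $T=x_j$ shows that $x_j^{q^r}$ belongs to the ideal generated by the $D_i$ over $R'$. By faithful flatness, the graded algebra $\Sym_R(P')/(D_0,\ldots,D_{r-1})$ vanishes in large degrees.

The relative Frobenius $\Sym_R(P')\to\Sym_R(P)$, given by $x\otimes 1\mapsto x^{p^a}$ for $x\in P$, is a finite map of $R$-algebras that multiplies degrees by $p^a$. The images of the $D_i$ under this map have the required property.
\end{proof}

We can now assemble the proof.

\begin{thm}
\label{thm:main}
For every commutative $\F_p$-algebra $R$ and every finitely generated projective $R$-module $P$ of constant rank $r \geq 1$, conditions \textup{(1)--(5)} of Theorem~\ref{thmintro:main} are equivalent.
\end{thm}

\begin{proof}
(1) $\Rightarrow$ (2). If $n([P]-r)=0$ with $n \geq 1$, then $P^{\oplus n}\oplus R^l\cong R^{nr+l}$ for some $l$. Choose such an isomorphism, and write $P$ as the image of an idempotent $N\times N$ matrix. These data define a morphism $f:\Spec R\to Y(r,N,n,l)$ with $f^*E\cong P$. By Lemma~\ref{lem:universal} and Theorem~\ref{thm:orbits}, there are $a<b$ with $F^{a*}E\cong F^{b*}E$. Since $f$ commutes with Frobenius, pulling back gives $F^{a*}P\cong F^{b*}P$.

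(2) $\Rightarrow$ (3) is Lemma~\ref{lem:lang}, and (2) $\Rightarrow$ (5) is Lemma~\ref{lem:dickson}.

(3) $\Rightarrow$ (4). A torsor under a finite $\F_p$-group scheme is finite locally free and faithfully flat, and any associated module becomes free over it.

(4) $\Rightarrow$ (1). If $P\otimes_RS\cong S^r$, then $[S]\cdot([P]-r)=0$ in $K_0(R)$. The rank of $S$ is everywhere positive, and classes of rank $0$ are nilpotent. So $[S]$ is invertible in $K_0(R)\otimes\Q$, and $[P]-r$ is torsion.

(5) $\Rightarrow$ (1). Let $\mathbb{P}=\op{Proj}\Sym_R(P)$ and $t=[{\mathcal O}(-1)]\in K_0(\mathbb{P})$. Since ${\mathcal O}(1)$ is generated by finitely many sections, the Koszul complex of these sections shows that $1-t$ is nilpotent. The elements given by (5), of degrees $d_1,\ldots,d_r$, have no common zero on $\mathbb{P}$. Their Koszul complex gives $\prod_i(1-t^{d_i})=0$. Each factor $1+t+\cdots+t^{d_i-1}$ is rationally invertible, so $(1-t)^r=0$ in $K_0(\mathbb{P})\otimes\Q$. On the other hand, the surjection $P\otimes{\mathcal O}(-1)\to{\mathcal O}$ gives $\sum_{i=0}^r(-1)^i[\Lambda^iP]\,t^i=0$. Subtracting the two relations, we find
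\[
\sum_{i=1}^r(-1)^i\Big([\Lambda^iP]-\binom{r}{i}\Big)t^i=0
\]
in $K_0(\mathbb{P})\otimes\Q$. By the projective bundle theorem, $t,\ldots,t^r$ is a basis of $K_0(\mathbb{P})$ over $K_0(R)$. The coefficient of $t$ yields $[P]=r$ in $K_0(R)\otimes\Q$.
\end{proof}

\begin{rem}
The integers $a$ and $b$ obtained in the proof depend only on $p$, $r$, $N$, $n$ and $l$, and not otherwise on $R$ or $P$. We do not give explicit bounds for them.
\end{rem}

\section{Applications}
We first prove Theorem~\ref{thmintro:stci}, and then record two further consequences of Theorem~\ref{thm:main}.

\subsection{Set-theoretic complete intersections}
We use the following theorem of Boraty\'nski \cite{Bor78}; see also \cite[Theorem 2.2]{Murthy94}. Its universal case is the ideal $(x_1,\ldots,x_c,z)$ on the quadric $\op{Q}_{2c}$ given by $\sum_i x_iy_i=z(1-z)$.

\begin{thm}[Boraty\'nski]
\label{thm:boratynski}
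Let $J$ be an ideal in a Noetherian ring $A$ such that $J=(f_1,\ldots,f_c)+J^2$, with $c \geq 1$. Then the ideal $(f_1,\ldots,f_{c-1})+J^{(c-1)!}$ is a quotient of a projective $A$-module of rank $c$.
\end{thm}

The next result does not require $I$ to be a local complete intersection ideal.

\begin{thm}
\label{thm:stci}
Assume $A$ is a Noetherian $\F_p$-algebra and $I\subset A$ is a proper ideal. Suppose $I/I^2$ is a quotient of a projective $A/I$-module $P$ of rank $c \geq 1$ that has torsion class. Then some ideal with the same radical as $I$ is a quotient of a projective $A$-module of rank $c$. If $A$ is a polynomial ring over a field, then $I$ is generated up to radical by $c$ elements.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main}, there are homogeneous elements of $\Sym_{A/I}(P)$, of degrees $d_1,\ldots,d_c>0$, that generate an ideal containing $\Sym^m(P)$ for some $m \geq 1$. Consider their images under the surjection
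\[
\Sym_{A/I}(P)\longrightarrow\bigoplus_{j\geq 0}I^j/I^{j+1},
\]
and lift these images to elements $f_i\in I^{d_i}$. Then $I^m\subset(f_1,\ldots,f_c)+I^{m+1}$. Multiplying by powers of $I$ and substituting repeatedly gives $I^m\subset(f_1,\ldots,f_c)+I^{2m}$.

Set $J=(f_1,\ldots,f_c)+I^m$. This ideal has the same radical as $I$, and it satisfies $J=(f_1,\ldots,f_c)+J^2$. The first assertion follows from Theorem~\ref{thm:boratynski}. The second then follows from the Quillen--Suslin theorem.
\end{proof}

Taking $P=I/I^2$ gives the first part of Theorem~\ref{thmintro:stci}. The second part is contained in the following corollary.

\begin{cor}
\label{cor:smooth}
Assume $k$ is a field of characteristic $p>0$ and $Z$ is a smooth affine $k$-variety of dimension $d$ such that $c_i(T_Z)$ is torsion for all $i>0$. For every closed embedding $Z\subset\A^n_k$ with $n>d$, the variety $Z$ is the zero set of $n-d$ polynomials.
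\end{cor}

\begin{proof}
The Chern character $K_0(Z)\otimes\Q\to CH^*(Z)\otimes\Q$ is an isomorphism, so $\Omega^1_{Z/k}$ has torsion class. If $I$ is the ideal of $Z$, the conormal sequence gives $[I/I^2]+[\Omega^1_{Z/k}]=n$. Hence $I/I^2$ is projective of rank $n-d$ and has torsion class. Now apply Theorem~\ref{thm:stci}.
\end{proof}

\begin{ex}
Corollary~\ref{cor:smooth} applies to every smooth affine variety with stably trivial tangent bundle. This includes smooth connected linear algebraic groups and smooth varieties that are complete intersections in some affine space. It also applies to the complement $Z$ of a hypersurface section in a smooth projective complete intersection. Indeed, ${\mathcal O}(1)$ has finite order on $Z$, and $[T_Z]$ is an integer combination of powers of $[{\mathcal O}(1)]$. In this last case the conormal module need not be stably free. For instance, on the complement of an irreducible hypersurface of degree $e$ in ${\mathbb P}^d$, the canonical class is non-zero whenever $e$ does not divide $d+1$.
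\end{ex}

\subsection{Local systems and finite morphisms}
Over a perfect ring the infinitesimal part of the structure group can be removed.

\begin{cor}
\label{cor:perfect}
Assume $R$ is a perfect $\F_p$-algebra. A projective $R$-module $P$ of rank $r \geq 1$ has torsion class if and only if it is associated with an \'etale $\op{GL}_r(\F_q)$-torsor for some power $q$ of $p$.
\end{cor}

\begin{proof}
Since $F$ is an automorphism of $R$, an isomorphism $F^{a*}P\cong F^{b*}P$ gives an isomorphism $P\cong F^{(b-a)*}P$. The result now follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:lang}.
\end{proof}

Finally, condition (5) is a form of Noether normalization over a base. Torsion in Picard groups is known to govern the existence of finite morphisms to projective space over one-dimensional bases \cite{CMPT,GLL}. For projective bundles in characteristic $p$, we obtain a criterion over any affine base.

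\begin{cor}
Assume $R$ is a commutative $\F_p$-algebra and $P$ is projective of rank $r \geq 1$. There is a finite $R$-morphism $\op{Proj}\Sym_R(P)\to{\mathbb P}^{r-1}_R$ pulling ${\mathcal O}(1)$ back to a positive power of ${\mathcal O}(1)$ if and only if $P$ has torsion class.
\end{cor}

\begin{proof}
Raising the elements in condition (5) to suitable powers makes their degrees equal. They then define a morphism as in the statement. It is proper, and it is affine because the pullback of ${\mathcal O}(1)$ is ample, so it is finite. Conversely, such a morphism is given by $r$ sections of some ${\mathcal O}(e)$, $e>0$, without common zero. These satisfy condition (5). Thus Theorem~\ref{thm:main} gives the result.
\end{proof}

\end{document}
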